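\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\A}{\mathfrak A}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Kb}{\overline K}
\newcommand{\ws}[1]{\langle #1\rangle}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title[Sparsity of special unramified liftings]{Sparsity of special unramified liftings: the Zilber--Pink problem modulo powers of $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Raynaud's local form of the Manin--Mumford theorem to the Zilber--Pink problem for the universal abelian variety, in every dimension. If unramified integral points on special subvarieties of dimension $e$ accumulate $p$-adically at the generic point of a subvariety $X$, then $X$ has codimension at most $e$ in a weakly special subvariety. We also prove a Tate--Voloch theorem for unramified prime-to-$p$ torsion in abelian schemes over an arbitrary base. For Hodge generic families and almost all $p$, sparsity holds already modulo $p^2$.
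\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Raynaud's proof of the Manin--Mumford conjecture for curves \cite{Ra} rests on a statement about congruences. For a curve of genus at least two in an abelian variety and a suitable prime $p$, only finitely many points of the special fibre lift to points of the curve modulo $p^2$ which are divisible by $p$. R\"ossler \cite{Ro} obtained a non-density statement in all dimensions modulo a large power of $p$. Scarponi \cite{Sc} showed that $p^2$ suffices for smooth subvarieties with trivial stabilizer when $p$ is large.

The Manin--Mumford conjecture is the first case of the Zilber--Pink conjecture, on which there has been much progress. Gao and Habegger \cite{GH} proved the relative Manin--Mumford conjecture, and Richard \cite{Ri} treats mixed Hecke orbits. The preprint \cite{OA1} treats all abelian varieties over $\overline\Q$, and a proof for mixed Shimura varieties has been announced \cite{OA2}. These statements concern points which lie on a subvariety $X$. They say nothing about points which are only congruent to points of $X$, as Raynaud's theorem does. The purpose of this paper is to prove the corresponding statements about congruences.

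Let $p$ be an odd prime and $K/\Q_p$ a finite extension. Let $R$ be the ring of integers of the completed maximal unramified extension of $K$, and put $R_n=R/p^{n+1}$. Let $k_0=\overline{\mathbb F}_p$ be its residue field. Let $\pi:\A\to\M$ be the universal principally polarized abelian scheme of dimension $g$ with level $N\ge3$ prime to $p$. We write $\ws X$ for the smallest weakly special subvariety containing an irreducible subvariety $X$. For $e\ge0$, let $\Sigma_e\subseteq\A(R)$ be either of the following sets:
\begin{itemize}
\item[(S)] the points lying on some special subvariety of dimension at most $e$;
\item[(I)] the points lying in an algebraic subgroup of dimension at most $e$ of a fibre isogenous to a fixed abelian scheme $A_0/\OO_K$.
\end{itemize}
We denote by $\Sigma_e(R_n)$ the image of $\Sigma_e$ in $\A(R_n)$. Our first result is proved in Section \ref{sparse}.

\begin{theo}[Sparsity of special unramified liftings]\label{A}
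Let $X\subseteq\A_K$ be a closed, geometrically irreducible subvariety, with closure $\X$ over $\OO_K$.
\begin{enumerate}
\item Every sequence in $\Sigma_e$ whose $p$-adic distance to $X$ tends to zero has a subsequence whose distance to $Y$ tends to zero, for some irreducible $Y\subseteq X_{\Kb}$ with
\[\dim Y+e\ge\dim\ws Y.\]
\item If $\dim X+e<\dim\ws X$, then for large $n$ the image of
\[\Sigma_e(R_n)\cap\X(R_n)\longrightarrow\X(k_0)\]
is nowhere Zariski dense in the special fibre.
\end{enumerate}
\end{theo}

When $\ws X$ is special, the inequality in (2) is exactly that of the Zilber--Pink conjecture. A single $n$ works for all special subvarieties at once. Case (I) includes the subvarieties of a fixed abelian variety, where $\ws X$ is the smallest coset containing $X$. One cannot replace weakly special by special subvarieties. For instance, if $E/\Z_p$ is an elliptic curve, $P$ is a point of its formal group and $a\in\Z_p$, then $(P,aP)$ is a limit of points in one-dimensional subgroups of $E^2$.

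For divisible points we can identify the limit set, in any abelian scheme.

\begin{theo}[Relative Tate--Voloch theorem]\label{B}
Let $\mathcal A\to S$ be an abelian scheme, with $S$ of finite type over $\OO_K$. Let $\X\subseteq\mathcal A$ be a closed subscheme, and let $\X^{\rm tor}$ be the reduced closure of the set of torsion points of $\X_K$. For every $j$ there is $n\ge j$ such that the image of
\[p^n\mathcal A(R_n)\cap\X(R_n)\longrightarrow\X(R_j)\]
is contained in $\X^{\rm tor}(R_j)$. In particular, prime-to-$p$ torsion points of $\mathcal A(R)$ which approach $\X$ must approach $\X^{\rm tor}$.
\end{theo}

The theorem of Gao and Habegger says that $\X^{\rm tor}_K$ is a proper subset of $\X_K$ if the latter is geometrically irreducible, generates the abelian scheme, and has dimension less than that of the fibres. Thus Theorem \ref{B} gives their statement modulo $p^n$.

For ordinary points and large $p$, the first level is enough.

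\begin{theo}[Sparsity modulo $p^2$]\label{C}
Let $X\subseteq\A$ be a closed, geometrically irreducible subvariety defined over a number field. For all but finitely many completions $K$ of that field at finite places, the following hold.
\begin{enumerate}
\item If $\dim X+e<\dim\ws X$ and $\Sigma_e$ is as in {\rm(S)}, the ordinary points in the image of $\Sigma_e(R_1)\cap\X(R_1)\to\X(k_0)$ are not Zariski dense.
\item If $\dim X<\dim\ws X-\dim\ws{\pi X}$, the ordinary points in the image of $p\A(R_1)\cap\X(R_1)\to\X(k_0)$ are not Zariski dense.
\end{enumerate}
If $\ws{\pi X}$ is a whole component of $\M$, the word ``ordinary'' can be deleted.
\end{theo}

Let us mention the closest earlier work. For a fixed semiabelian variety over $\overline\Q_p$, the conjecture of Tate and Voloch \cite{TV} was proved by Scanlon \cite{Sca}. Versions for ordinary CM points are due to Habegger \cite{Ha} and Qiu \cite{Qi}. Dogra \cite{Do} and Dogra--Pandit \cite{DP} study unlikely intersections by $p$-adic methods, in the line of Buium \cite{Bu}. The preprint \cite{DS} concerns the unramified Zilber--Pink problem in abelian varieties. We have not been able to consult \cite{DS} or \cite{OA2}, and our proofs use none of the global results above.

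The proofs of Theorems \ref{A} and \ref{B} go as follows. We replace a sequence by a limit point $x$ over a large field of Witt vectors. Crystalline theory transports the Hodge filtrations of the Frobenius conjugates of $x$ to a single vector space, where any $m$ of them depend on only $me+O(1)$ parameters. These relations are analytic, so they can be differentiated. We then apply Gao's Ax--Schanuel theorem on $X^m$, to conjugates which are infinitely far apart, and let $m$ grow. The combination of $p$-adic periods with Ax--Schanuel follows Lawrence--Venkatesh \cite{LV} and \cite{Do}. Theorem \ref{C} comes from differentiating a lifting of Frobenius, as in \cite{Sc} and in the work of Dwork and Ogus \cite{DO}.

We conclude with the limits of these results. They concern points with good reduction and bounded ramification. The level $n$ in Theorems \ref{A} and \ref{B} is not effective. Theorem \ref{C} does not recover Scarponi's theorem at non-ordinary primes.

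\section{Notations}\label{not}

We keep the notation of the Introduction and add the following.
\begin{itemize}
\item $\mathbb F_q$ is the residue field of $K$ and $\varpi$ is a uniformizer. We fix an isomorphism $\Kb\simeq\C$.
\item For an algebraically closed field $k\supseteq k_0$, we put $\OO_\Lambda=\OO_K\otimes_{W(\mathbb F_q)}W(k)$. Its fraction field is $\Lambda$, and $\overline\Lambda\supseteq\Kb$ is an algebraic closure.
\item $\sigma$ is the $K$-linear automorphism of $\Lambda$ induced by the $q$-th power map of $k$. Its fixed field is $K$. To \emph{enlarge $K$} is to replace $K$, $\Lambda$, $\sigma$ by $K'$, $\Lambda K'$ and the corresponding Frobenius, with $K'/K$ finite.
\item The \emph{locus} of a point over an algebraically closed field $C$ is the smallest $C$-subvariety containing it. By default $C=\Kb$.
\item $A_x$ is the fibre containing a point $x$ of an abelian scheme, and $\overline{\Z x}\subseteq A_x$ is the smallest algebraic subgroup containing $x$.
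\item $\G$ is the Grassmannian of $(g+1)$-planes in a space of dimension $2g+1$.
\item The distance from an integral point $t$ to a subvariety $Y$ is the supremum of $|f(t)|$, over local integral equations $f$ of the closure of $Y$.
\end{itemize}

Homomorphisms between abelian varieties with rational $N$-torsion are defined over the base field \cite{Si}. This applies to all abelian schemes over $\OO_\Lambda$.

Fix a nonprincipal ultrafilter on $\N$ and let $k$ be the ultrapower of $k_0$. The ultrapower of $R_j$ is then $\OO_\Lambda/p^{j+1}$. Hence, if $\mathcal Y$ is of finite type over $\OO_K$, a sequence $t_n\in\mathcal Y(R_n)$, or $t_n\in\mathcal Y(R)$, has a \emph{limit} $x\in\mathcal Y(\OO_\Lambda)$. Limits commute with $\sigma$ and with morphisms of $p$-adic formal schemes topologically of finite type over $\OO_K$. For $t_n\in\mathcal Y(R)$, the limit lies on a subvariety $Y$ over $\Kb$ if and only if the distance from $t_n$ to $Y$ tends to zero along the ultrafilter.

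\section{The Frobenius tubes and the periods of a point}

A point $x$ of $\A$ defines the $1$-motive $M_x=[\Z\to A_x]$, $1\mapsto x$. The de Rham realizations of these $1$-motives form a vector bundle $\W$ on $\A$ with an integrable connection and a horizontal exact sequence
\[0\to\HH\to\W\xrightarrow{\ \epsilon\ }\OO\to0,\]
where $\HH_x=H_1^{\rm dR}(A_x)$. The Hodge subbundle $\F\subseteq\W$ has rank $g+1$ and surjects onto $\OO$. On $p$-adic completions, $\W$ with its connection is the value of the covariant Dieudonn\'e crystal of $M_x[p^\infty]$ (see \cite{AB,BBM}).

Consider in the special fibre of $\A^n_{\OO_K}$ the graph of points $(x,x^q,\dots,x^{q^{n-1}})$. Let $\mathcal T_n$ be the $p$-adic completion of the dilatation along this graph \cite[3.2]{BLR}. We call it the \emph{Frobenius tube}. It is quasi-compact, and its generic fibre is open in the analytification of $\A_K^n$. For $K=\Q_p$, the special fibre of $\mathcal T_2$ is the Greenberg transform used in \cite{Sc}.

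Let $G_0,\dots,G_{n-1}$ be the $p$-divisible groups of the $n$ tautological $1$-motives on $\mathcal T_n$. Modulo $\varpi$, relative Frobenius gives isogenies $G_0\to G_i$. By rigidity they lift uniquely to quasi-isogenies modulo $p$. Applying the Dieudonn\'e functor to their inverses, we obtain horizontal isomorphisms
\[\tau_i:{\rm pr}_i^*\W[1/p]\xrightarrow{\ \sim\ }{\rm pr}_0^*\W[1/p],\qquad \epsilon\circ\tau_i=\epsilon .\]
For $x\in\A(\OO_\Lambda)$, the tuple $j_n(x)=(x,\sigma x,\dots,\sigma^{n-1}x)$ lies in $\mathcal T_n(\OO_\Lambda)$. We define the \emph{periods} of $x$ to be the subspaces
\[P_i(x)=\tau_i(\F_{\sigma^ix}[1/p])\subseteq\W_x[1/p],\qquad F_i(x)=P_i(x)\cap\HH_x[1/p].\]
They do not depend on $n>i$. For $I=(i_1,\dots,i_m)\in\N^m$, put $P_I(x)=(P_{i_a}(x))_a$. After a choice of basis this is a point of $\G^m$.

The same construction defines $\tau_i$ for any $p$-divisible group over $\OO_\Lambda$. It is functorial, because relative Frobenius is. The semilinear map $\tau_i\circ\sigma^i$ is induced by a power of the crystalline Frobenius, up to a Tate twist.

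\begin{lemma}\label{special}
There are a constant $c$ and closed ${\rm GL}_{2g+1}$-stable subsets $Z_I\subseteq\G^m_K$, for $m\ge1$ and $I\in\N^m$, such that:
\begin{enumerate}
\item $\dim Z_I\le me+c$, and the degree of $Z_I$ is bounded in terms of $m$ and $g$;
\item $P_I(x)\in Z_I$ whenever $x$ is a point of $\Sigma_e$ or a limit of such points.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally on $\mathcal T_n$, the condition $P_I\in Z_I$ is the vanishing of finitely many functions. It therefore passes to limits, and we need only consider $t\in\Sigma_e$. We invert $p$ throughout.

Let $H$ be the identity component of $\overline{\Z t}$ and let $h=\dim H$. Choose $\nu\ge1$ with $\nu t\in H$. The $1$-motive $[\Z\to H]$, $1\mapsto\nu t$, defines a subspace $\Pi\subseteq\W_t$ of dimension $2h+1$. Its intersection with $\F_t$ has dimension $h+1$ and is not contained in $\HH_t$. By functoriality, $\tau_i$ carries the corresponding subspace for $\sigma^it$ to $\Pi$. So for every $i$ we have
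\begin{equation}\label{pi}
\dim(F_i(t)\cap\Pi)=h,\qquad P_i(t)=F_i(t)+\text{a line of $\Pi$ not in $\HH_t$}.
\end{equation}
Once $\Pi$ and $F_i(t)$ are given, $P_i(t)$ depends on $h$ parameters.

In case (I), an isogeny $A_0\to A_t$ identifies the $F_i(t)$ with subspaces of $H_1^{\rm dR}(A_0)$ which are defined over $K$ and independent of $t$. Let $Z_I$ be the closure of the ${\rm GL}_{2g+1}$-orbit of the set of tuples satisfying \eqref{pi} with these subspaces, for some $\Pi$ and some $h\le e$. It has the required dimension. Its degree is bounded because it is the closure of a member of a constructible family depending only on $m$ and $g$.

In case (S), Greenberg's approximation theorem \cite{Gr} lets us approximate $t$ by algebraic points of $\A(R)$ on the same special subvariety. We may thus assume that $t$ is algebraic. A special subvariety is, after a finite cover, a torsion translate of an abelian subscheme over a special subvariety $T_0\subseteq\M$. Hence $\pi(t)\in T_0$ with $\dim T_0+h\le e$.

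Let $G\subseteq{\rm GL}(\HH_t)$ be the group fixing the de Rham components of all Hodge tensors of $A_t$; it is a form of the Mumford--Tate group \cite{De}. A cocharacter of $G$ splits the Hodge filtration, and the orbit $G\cdot F_0(t)$ has dimension at most $\dim T_0$. By the theorem of Blasius and Wintenberger \cite{Bl}, these tensors are crystalline and fixed by Frobenius. So $\tau_i$ carries $\sigma^iG$ to $G$. It follows that each $F_i(t)$ is split by a cocharacter of $G$ with weights $0$ and $1$, and has a $G$-orbit of dimension at most $\dim T_0$.

A maximal torus of $G$ has at most $2^{2g}$ such cocharacters. Therefore all the $F_i(t)$ lie in at most $2^{2g}$ orbits of $G^{\rm der}$. By \eqref{pi}, all the $P_i(t)$ lie in one constructible subset $Y_t\subseteq\G$ of dimension at most $e$. There are finitely many conjugacy classes of connected semisimple subgroups of ${\rm GL}_{2g}$. So the $Y_t$ belong to a single ${\rm GL}_{2g+1}$-stable constructible family, defined over $\Q$, of sets $Y$ of dimension at most $e$. We take for $Z_I$ the closure of the union of the sets $Y^m$.
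\end{proof}

\begin{lemma}\label{div}
Let $x\in\A(\OO_\Lambda)$ be divisible by every power of $p$ in $A_x(\Lambda)$. Then for every $n$ there is $w\in\bigcap_{i<n}P_i(x)$ with $\epsilon(w)=1$.
\end{lemma}

\begin{proof}
Choose $c$ such that $p^c\tau_i$ is integral on $\mathcal T_n$ for all $i<n$. Write $x=p^jz$. The morphism $(1,p^j):M_z\to M_x$ induces $\mu:\W_z\to\W_x$. This map preserves $\epsilon$, is multiplication by $p^j$ on $\HH$, and sends $P_i(z)$ to $P_i(x)$.

Choose integral vectors $w_i\in\F_{\sigma^iz}$ with $\epsilon(w_i)=1$. Then $\tau_iw_i-w_0\in p^{-c}\HH_z$, so
\[\mu(w_0)\in P_i(x)+p^{j-c}\HH_x\quad(i<n),\qquad\epsilon(\mu w_0)=1 .\]
The linear system $w\in P_i(x)$, $\epsilon(w)=1$ thus has solutions to arbitrary precision. The image of a linear map of finite-dimensional $\Lambda$-spaces is closed, so the system has an exact solution.
\end{proof}

\section{The geometry of weakly special subvarieties}

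We collect here the results of Gao that we need. Weakly special subvarieties of $\A^m$ are the components of the members of countably many families defined over $\overline\Q$. The notion therefore makes sense over any algebraically closed field $C\supseteq\overline\Q$. We write $\ws y_C$ for the weakly special closure of the locus of a point $y$ over $C$, and we regard $\M$ as the zero section of $\A$.

Consider the homomorphisms $\alpha:A_y\to Q$ to abelian varieties, over an algebraic closure of $C(y)$, of the following two kinds:
\begin{itemize}
\item[(a)] $\alpha(y)$ is torsion;
\item[(b)] $Q$ is defined over $C$ and $\alpha(y)\in Q(C)$.
\end{itemize}
Let $B_{y/C}$ be the identity component of the intersection of their kernels. After a finite cover, a weakly special subvariety is the translate of an abelian subscheme, over a weakly special base, by a torsion section and a constant section. This description \cite[Prop.~5.3]{G2} gives
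\begin{equation}\label{dim}
\dim\ws y_C=\dim\ws{\pi y}_C+\dim B_{y/C}.
\end{equation}
We write $B_X$ for $B_{y/C}$ when $y$ is the generic point of $X$.

Let $u:D\to\A(\C)$ uniformize a connected component. Taking the Hodge subspace in a horizontal basis of $\W$ realizes $D$ as an open subset of a locally closed subvariety of $\G$. Zariski closures below are taken in $\G^m$.

\begin{theo}[{\cite[Thm.~3.5]{G1}}]\label{AS}
For an irreducible analytic subset $Z\subseteq D^m$, with $Y$ the Zariski closure of $u(Z)$, we have
\[\dim Y+\dim Z^{\rm Zar}\ge\dim Z+\dim\ws Y.\]
\end{theo}

Weakly special subvarieties are bi-algebraic. Hence the Zariski closure of a component of $u^{-1}(X)$ is also that of a component of $u^{-1}\ws X$, and it has dimension $\dim\ws X$. It follows that $\ws{X^m}=\ws X^m$, and by \eqref{dim} that $B_{X^m}$ is the product of the groups $B_X$ of the factors.

\begin{lemma}\label{diffAS}
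Let $(E,\partial)$ be a differential field with algebraically closed constant field $C\supseteq\overline\Q$, and let $y=(y_1,\dots,y_m)\in\A^m(E)$. Suppose that each $\W_{y_a}$ has a horizontal basis, and let $P_a\in\G(E)$ be $\F_{y_a}$ written in that basis. Then
\[\trdeg_CC(y)+\trdeg_CC(P_1,\dots,P_m)\ge\dim\ws y_C .\]
Moreover, the subspace $P_a\cap\HH$ has transcendence degree at most $\dim\ws{\pi y_a}_C$ over $C$.
\end{lemma}

\begin{proof}
A differential field is linearly disjoint, over its constants, from the constants of any extension. We may therefore assume that $E$ is countable. Choose an embedding of fields $E\subseteq\C$ over $\overline\Q$. The Taylor map $f\mapsto\sum_j\partial^jf\cdot t^j/j!$ embeds $E$ in $(\C[[t]],d/dt)$ and preserves the quantities in question.

Now $y$ is a formal arc. Up to constant linear transformations, $(P_a)$ is a lift $\tilde y$ of this arc to $D^m$. Let $Y$ and $\tilde Y$ be the Zariski closures of $y$ and $\tilde y$. The arc $\tilde y$ lies in some irreducible component $Z$ of $u^{-1}(Y)\cap\tilde Y$, and $u(Z)$ is Zariski dense in $Y$. Theorem \ref{AS} gives the inequality. The last assertion holds because the lift of $\pi y_a$ lies in a component of $u^{-1}\ws{\pi y_a}$, which is algebraic.
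\end{proof}

\begin{lemma}\label{rigid}
Let $S\subseteq\M_{\Kb}$ be weakly special and let $C\supseteq\Kb$ be algebraically closed. A weakly special subvariety of $S_C^m$ which dominates every factor is defined over $\Kb$.
\end{lemma}

\begin{proof}
Up to a finite cover, $S$ is a connected Shimura variety with adjoint group $G$. A weakly special subvariety of $S^m$ is the image of $S'\times\{s''\}$, where $S'\times S''$ maps onto a special subvariety of this product \cite[Part I]{Mo}. If it dominates every factor, then the group of $S'$ surjects onto every factor of $G^m$. The group of $S''$ centralizes it, so is trivial. Thus the subvariety is special in the product of the covers, and there are only countably many possibilities. A subvariety not defined over $\Kb$ has uncountably many conjugates under ${\rm Aut}(C/\Kb)$.
\end{proof}

The last result is the case of maximal rank in Gao's formula for the rank of the Betti map.

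\begin{theo}[{\cite[Thm.~1.1]{G2}}]\label{betti}
Let $Y$ be an irreducible subvariety of a complex abelian scheme, with geometric generic point $y$. Consider the quotients $A'$ of $A_y$ in which the image $y'$ of $y$ generates a Zariski dense subgroup. Suppose that no such pair $(A',y')$ is defined over an algebraically closed field of transcendence degree less than $\dim A'$ over $\C$. Then the Betti map of $Y$ has generic rank $2\dim\overline{\Z y}$. In particular, the torsion points of $Y$ are Zariski dense.
\end{theo}

\section{Sparsity of special unramified liftings}\label{sparse}

Let $x\in\A(\OO_\Lambda)$ and suppose that its locus $X$ is defined over $K$. Then each $\sigma^ix$ also has locus $X$. We begin with two lemmas on these conjugates.

\begin{lemma}\label{dense}
There is an ultrafilter $\mathcal U$ on $\N$ such that, for every proper closed subset of $X_{\overline\Lambda}$, the point $\sigma^ix$ lies outside it for $\mathcal U$-almost all $i$.
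\end{lemma}

\begin{proof}
Let $f_1,\dots,f_r$ be $K$-linearly independent functions on an affine open subset of $X$. The elements $f_a(x)\in\Lambda$ are linearly independent over the fixed field of $\sigma$. So their Casorati determinant $\det(f_a(\sigma^ix))_{0\le i<r,\,1\le a\le r}$ is nonzero. Hence the points $\sigma^ix$ are Zariski dense in the irreducible variety $X_{\overline\Lambda}$, and the required sets of indices generate a proper filter.
\end{proof}

\begin{lemma}\label{field}
For $I\in\N^m$ there is a differential field $E_I$ with constants $\Kb$ and the following properties. It contains, over $\Kb$, the coordinates of the points $\sigma^{i_a}x$ and of the maps $\tau_{i_a}:\W_{\sigma^{i_a}x}\to\W_x$. These maps are horizontal, and $\W_x$ has a horizontal basis over $E_I$.
\end{lemma}

\begin{proof}
Take $n>\max I$ and an affine open ${\rm Spf}\,B\subseteq\mathcal T_n$ containing $j_n(x)$. The image of $B[1/p]$ in $\Lambda$ is an affinoid domain. Let $E$ be its fraction field. Completing at a regular maximal ideal embeds this domain in $K'[[t_1,\dots,t_r]]$, with $K'/K$ finite, compatibly with continuous differentials. Over this power series ring the $\tau_i$ are horizontal and the integrable connection has a horizontal basis.

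Embed $K'$ in $\Kb$ over $E\cap\Kb$. Then $E\Kb$ embeds in $E_I=\Kb((t_1))\cdots((t_r))$. Put $\partial=\sum\lambda_jt_j\,\partial/\partial t_j$, where the $\lambda_j\in\Q_p$ are linearly independent over $\Q$. Distinct monomials have distinct eigenvalues, so the constants are $\Kb$.
\end{proof}

The next proposition is the main step of the paper.

\begin{prop}\label{key}
Let $x$ and $X$ be as above.
\begin{enumerate}
\item If $P_I(x)\in Z_I$ for all $I$, with $Z_I$ as in Lemma \ref{special}, then $\dim X+e\ge\dim\ws X$.
\item If $x$ is divisible by every power of $p$ in $A_x(\Lambda)$, then $\dim X\ge\dim B_X$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $S=\ws{\pi X}$. In case (2), put $e=\dim S$ and $c=2g+1$. By \eqref{dim}, we have to prove in both cases that $\dim X+e\ge\dim\ws X$.

Fix $m$, and give $\N^m$ the product ultrafilter. Thus a property holds for almost all $I$ if for $\mathcal U$-almost all $i_1$, for $\mathcal U$-almost all $i_2$, and so on, it holds for $(i_1,\dots,i_m)$. Let $E$ be the ultraproduct of the differential fields $E_I$. Its constant field $C$ is an ultrapower of $\Kb$. The tuples $(\sigma^{i_a}x)_a$ define a point $y=(y_a)\in X^m(E)$, with two properties:
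\begin{itemize}
\item the locus of $y$ over $\Kb$ is $X^m$, by Lemma \ref{dense};
\item the locus of each $y_a$ over $C$ is $X_C$, since no $\sigma^ix$ lies on a proper $\Kb$-subvariety of $X$.
\end{itemize}
The locus of $y$ over $C$ may be smaller than $X^m_C$. Step 2 deals with this.

\emph{Step 1: the periods.} Transport a horizontal basis of $\W_x$ by the maps $\tau_{i_a}^{-1}$. This gives horizontal bases of the $\W_{y_a}$, in which the tuple of Hodge subspaces is the ultraproduct $P=(P_a)$ of the $P_I(x)$. We claim that
\begin{equation}\label{per}
\trdeg_CC(P)\le me+c .
\end{equation}
In case (1) the $Z_I$ have bounded degree. Their ultraproduct is therefore a closed subset of $\G^m_C$ of dimension at most $me+c$, and it contains $P$. In case (2), the linear system of Lemma \ref{div} is solvable over each $E_I$. So there is one vector $w$ over $E$ such that each $P_a$ is spanned by $w$ and $P_a\cap\HH$. The last assertion of Lemma \ref{diffAS} then gives \eqref{per}.

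\emph{Step 2: the weakly special closure.} We claim that
\begin{equation}\label{defect}
\dim\ws y_C-\trdeg_CC(y)\ge m(\dim\ws X-\dim X).
\end{equation}
The variety $\ws{\pi y}_C\subseteq S^m_C$ dominates every factor. By Lemma \ref{rigid} it is defined over $\Kb$. It therefore contains $(\pi X)^m$, and so it equals $S^m_C$.

Taking products of homomorphisms, we write $B_{y/C}=(\ker\beta\cap\ker\alpha)^0$, with $\beta$ of kind (a) and $\alpha:A_y\to Q$ surjective of kind (b). The homomorphism $\beta$ kills $B_{y/\Kb}=\prod_aB_{y_a/\Kb}$. Each field $\Kb(y_a)$ is linearly disjoint from $C$ over $\Kb$. So every isogeny factor of $A_{y_a}$ defined over $C$ is, up to isogeny, defined over $\Kb$. We may thus assume that $Q$ is defined over $\Kb$.

The restriction $\alpha_a$ of $\alpha$ to $A_{y_a}$ is then defined over $\Kb(y_a)$. Hence $\alpha_a(y_a)=f_a(y_a)$ for a rational map $f_a:X\dashrightarrow Q$ over $\Kb$. Let $Y_a$ be the closure of its image. We show that $Y_a$ is a coset.

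For almost all $I$ we have $\sum_af_a(\sigma^{i_a}x)\in Q(\Kb)$. Fix $a$ and admissible values of $i_1,\dots,i_{a-1}$, and let $J\in\mathcal U$ be the set of admissible values of $i_a$. Any two elements $j,j'\in J$ can be completed by the same values of $i_{a+1},\dots,i_m$. Therefore
\[f_a(\sigma^jx)-f_a(\sigma^{j'}x)\in Q(\Kb)\qquad(j,j'\in J).\]
Both terms are generic points of $Y_a$ over $\Kb$, so their difference stabilizes $Y_a$. By Lemma \ref{dense}, the points $f_a(\sigma^jx)$, $j\in J$, are Zariski dense in $(Y_a)_{\overline\Lambda}$. As they lie in one orbit of the stabilizer, $Y_a$ is a translate of an abelian subvariety $Q_a$.

Put $\kappa=\dim\sum_aQ_a$. The composite of $\alpha_a$ with $Q\to Q/Q_a$ is of kind (b) over $\Kb$, so $\alpha_a(B_{y_a/\Kb})\subseteq Q_a$. Consequently
\[\dim B_{y/C}\ge m\dim B_X-\kappa .\]
On the other hand, $\alpha(y)\in Q(C)$ is a generic point of $\sum_aY_a$ over $\Kb$, and its coordinates lie in $\Kb(y)$. Hence
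\[\trdeg_CC(y)\le m\dim X-\kappa .\]
Together with \eqref{dim}, these two inequalities prove \eqref{defect}.

\emph{Step 3: conclusion.} Lemma \ref{diffAS}, \eqref{per} and \eqref{defect} give
\[m(\dim\ws X-\dim X)\le me+c.\]
Since $c$ does not depend on $m$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(1) Let $x$ be the limit of the sequence, as in Section \ref{not}, and let $Y\subseteq X_{\Kb}$ be its locus. The distance to $Y$ tends to zero along a subsequence. Enlarge $K$ so that $Y$ is defined over $K$; the sequence still lies in $\Sigma_e$. Lemma \ref{special} and Proposition \ref{key} give $\dim Y+e\ge\dim\ws Y$.

(2) The images decrease with $n$. If the assertion fails, they are all dense in one irreducible component $X_0$ of the geometric special fibre, and $\dim X_0=\dim X$. Choose $t_n\in\Sigma_e$ lying on $\X$ modulo $p^{n+1}$, whose reductions lie in $X_0$ and eventually avoid each of its countably many proper closed subsets. The closure of a proper subvariety $Y\subset X_{\Kb}$ has special fibre of dimension less than $\dim X$. So $t_n$ is at distance $1$ from $Y$ for large $n$. Thus (1) can only hold with $Y=X_{\Kb}$, which contradicts the hypothesis.
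\end{proof}

\section{Divisible liftings in abelian schemes}

For divisible points, the constant sections in \eqref{dim} play no role.

\begin{lemma}\label{sharp}
Let $A$ be an abelian scheme over $\OO_\Lambda$ and let $x\in\bigcap_jp^jA(\Lambda)$. Suppose that $(A_{\overline\Lambda},x)$ is defined over an algebraically closed field $E$ with $\Kb\subseteq E\subseteq\overline\Lambda$. Then $\trdeg_{\Kb}E\ge\dim\overline{\Z x}$.
\end{lemma}

\begin{proof}
By Zarhin's trick \cite{Za} we may replace $A$ by the principally polarized abelian scheme $(A\times A^\vee)^4$. It has a level structure, as $\OO_\Lambda$ is strictly henselian. So $x$ is a point of a universal family, with coordinates in $E$. After enlarging $K$, Proposition \ref{key}(2) gives $\trdeg_{\Kb}E\ge\dim B_{x/\Kb}$. It remains to show that every homomorphism $\alpha:A\to Q$ of kind (b) over $\Kb$ is of kind (a).

Enlarge $K$ so that $Q$, its $N$-torsion and $b=\alpha(x)$ are defined over $K$. Then $\alpha$ is defined over $\Lambda$, so $b\in p^jQ(\Lambda)$ for every $j$. The division points are algebraic over $K$, hence defined over $\Lambda\cap\Kb=K^{\rm ur}$. The kernel of $Q(K)/p^j\to Q(K^{\rm ur})/p^j$ embeds in $H^1(K^{\rm ur}/K,Q(K^{\rm ur})[p^j])$. This group has the same order as $Q(K)[p^j]$, which is bounded. So a fixed multiple of $b$ is divisible by every power of $p$ in $Q(K)$. Since $Q(K)$ has a subgroup of finite index isomorphic to some $\Z_p^r$, the point $b$ is torsion.
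\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that the assertion fails for some $j$. For $n\ge j$, choose $t_n\in p^n\mathcal A(R_n)\cap\X(R_n)$ whose image is not in $\X^{\rm tor}(R_j)$. The limit $x$ lies in $\X(\OO_\Lambda)$ but not in $\X^{\rm tor}(\OO_\Lambda)$. So its locus $Y\subseteq\X_{\Kb}$ is not contained in $\X^{\rm tor}_{\Kb}$.

Taking limits of division points shows that $x$ is divisible by every power of $p$ in $A_x(\Lambda)$. The same holds for its image in every quotient of $A_x$, since these quotients are defined over $\OO_\Lambda$. By Lemma \ref{sharp}, $Y$ satisfies the hypothesis of Theorem \ref{betti}. Hence torsion points are dense in $Y$, a contradiction.

The last assertion follows because prime-to-$p$ torsion points are divisible by every power of $p$.
\end{proof}

\section{Liftings modulo $p^2$}

In this last section $X$ is defined over a number field, and $d=\dim X$. We discard finitely many primes and shrink $\X$, so that it is smooth with geometrically irreducible fibres and $R=W(k_0)$.

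Let $x$ be a geometric point of $\X$, of characteristic $0$ or $p>s$. On the $s$-th infinitesimal neighbourhood of $x$ in its fibre, the connection trivializes $\W$. Given a complement $L$ of $\F_x$ in $\W_x$, the bundle $\F$ becomes the graph of a map $\rho$ with values in ${\rm Hom}(\F_x,L)$. Let $V_s$ be the span of the Taylor coefficients of $\rho$. Let $V_s^0\subseteq V_s$ consist of the maps vanishing on $\F_x\cap\HH_x$.

\begin{lemma}\label{jets}
There is $s$ such that, in all sufficiently large characteristics and for all $(x,L)$,
\[\dim V_s\ge\dim\ws X,\qquad\dim V_s^0\ge\dim B_X.\]
If $\ws{\pi X}$ is a component of $\M$, almost all special fibres of $\X$ are generically ordinary.
\end{lemma}

\begin{proof}
Over $\C$, the union of the $V_s$ is the linear span of the germ of $u^{-1}(X)$ in an affine chart of $\G$. It contains the Zariski closure of this germ, hence a germ of $u^{-1}\ws X$. The fibre of the latter over the base point has dimension $\dim B_X$, and along it $\F\cap\HH$ is constant. So for each complex pair $(x,L)$ both inequalities hold for large $s$.

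The sets of pairs for which they fail form a decreasing sequence of constructible sets defined over a number field, with no common complex point. By compactness of the constructible topology, one of them is empty in characteristic zero. By Chevalley's theorem it is empty in almost all characteristics.

For the last assertion, apply the same argument to pairs $(x,L')$ with $L'\subseteq\HH_x$ Lagrangian, and to the determinant of $L'\oplus(\F\cap\HH)\to\HH$. Over $\C$ this determinant is not identically zero, because the periods are Zariski dense in the Lagrangian Grassmannian. So it vanishes to bounded order in all large characteristics. Take for $L'$ the conjugate filtration, which is horizontal. The determinant is then the Hasse invariant, up to a unit.
\end{proof}

We recall Serre--Tate theory \cite{Ka,DI}, which applies to $1$-motives by \cite{BM}. Let $x\in\A(k_0)$ be ordinary, and write $T$ for the \'etale $p$-adic Tate module. The completion of $\A_R$ at $x$ is a formal torus of dimension $r=\dim\A_K$. Its characters are generated by the parameters $\mathbf q(\mu,\chi)$, for $\mu\in TM_x$ and $\chi\in TA_x^\vee$, subject to the symmetry imposed by the polarization. Those with $\mu\in TA_x$ come from $\M$.

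In terms of bases of the Tate modules, $\W$ has a basis $a_i,b_j$ on this torus, with the $b_j$ spanning $\F$ and
\[\nabla a_i=0,\qquad\nabla b_j=\sum_ia_i\otimes d\log\mathbf q_{ij}.\]
So, if $L$ is spanned by the $a_i$, the map $\rho$ is the truncation of $(\log\mathbf q_{ij})$.

Division by the canonical subgroup defines a Frobenius lifting $\varphi$ on the $p$-adic completion of the ordinary locus. It satisfies $\varphi^*\mathbf q=\mathbf q^p$ for every character $\mathbf q$. The $1$-forms modulo $p$ fixed by $p^{-1}\varphi^*$ therefore form an \'etale $\mathbb F_p$-local system $\mathbb L$ of rank $r$, whose stalk at $x$ consists of the forms $d\log\mathbf q$. For a lifting $t\in\A(R_1)$ of $x$, let $\mathbb L(t)\subseteq\mathbb L_x$ be the subspace of the forms $d\log\mathbf q$ with $\mathbf q(t)=1$. This condition depends only on $\mathbf q$ modulo $p$-th powers.

\begin{lemma}\label{chars}
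\begin{enumerate}
\item If $t\in\Sigma_e(R_1)$ in case {\rm(S)}, then $\dim\mathbb L(t)\ge r-e$.
\item If $t\in p\A(R_1)$, then $\mathbb L(t)$ contains $g$ forms which are linearly independent on the tangent space of the fibre of $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lift $t$ to $\Sigma_e$, and take $T_0$, $H$, $h$ and $\nu$ as in the proof of Lemma \ref{special}. Since $1+pR$ is torsion free, the characters trivial at $t$ form a saturated submodule. It suffices to bound its rank.

By Noot's theorem (\cite{No}, \cite[Part II]{Mo}), the completion of the closure of $T_0$ at $\pi x$ is a union of torsion translates of formal subtori of dimension $\dim T_0$. This gives $r-g-\dim T_0$ independent characters coming from $\M$.

Next, the image of $\nu t$ in $A'=A_t/H$ is zero, so $M_{\nu t}$ maps to the split $1$-motive $[\Z\xrightarrow{0}A']$. Choose an element of $TM_{\nu t}$ whose image in $\Z_p\oplus TA'$ is nonzero and lies in $\Z_p$. Let $\mu$ be its image under $(\nu,1):M_{\nu t}\to M_t$. By functoriality, $\mathbf q(\mu,\chi)$ is trivial at $t$ for every $\chi$ coming from $TA'^\vee$. These give $g-h$ characters which are independent modulo those from $\M$. The total is $r-\dim T_0-h\ge r-e$.

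(2) Write $t=pz$. Choose $\mu'\in TM_z$ mapping to $1\in\Z_p$, and let $\mu$ be its image under $(1,p):M_z\to M_t$. The value of $\mathbf q(\mu,\chi)$ at $t$ is the $p$-th power of the value of $\mathbf q(\mu',\chi)$ at $z$, hence is $1$ in $R_1$. As $\chi$ runs through a basis, these characters are coordinates on the fibre.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $p$ large enough for Lemma \ref{jets}, and suppose that the ordinary points in question are dense. Choose a connected affine $U$, \'etale over the ordinary locus of $\X_{k_0}$, on which $\mathbb L$ is constant. Since $\mathbb L$ has finitely many subspaces, there are $\mathbb F_p$-independent sections $\omega_1,\dots,\omega_l$ of $\mathbb L$ with the following property: a dense set of points of $U$ have a lifting $t\in\X(R_1)$ with all $\omega_j\in\mathbb L(t)$. By Lemma \ref{chars} we can take $l=r-e$ in case (1). In case (2) we can take $l=g$, with the $\omega_j$ independent on the fibres of $\pi$. Let $\eta_j\in\Omega_U$ be the restriction of $\omega_j$.

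Let $\tilde U$ be the \'etale lifting of $U$ over $\X_{R_1}$, and choose a Frobenius lifting $\psi$ on $\tilde U$. The difference $(\psi^*-\varphi^*)/p$, applied to functions on $\A$, defines a $p$-linear map $\Omega_\A|_U\to\OO_U$. Let $h_j\in\OO(U)$ be the image of $\omega_j$. If $\omega_j=d\log\mathbf q_j$ at a closed point, then in the completed local ring of $\tilde U$ we have
\[\psi^*\mathbf q_j=\mathbf q_j^p(1+ph_j).\]
Write $\xi$ for the $p$-linear endomorphism $p^{-1}\psi^*$ of $\Omega_U$. Taking logarithmic derivatives gives
\begin{equation}\label{xi}
\xi(\eta_j)=\eta_j+dh_j .
\end{equation}

Let $t\in\tilde U(R_1)$ be one of our liftings, with reduction $x$. Then $(\sigma\circ t^*-t^*\circ\psi^*)/p$ defines a $p$-linear form $v$ on the cotangent space of $U$ at $x$. Applying it to $\mathbf q_j$ and using $\mathbf q_j(t)=1$, we find $v(\eta_j)=-h_j(x)$.

Now let $\sum c_j\eta_j=0$ be any relation with $c_j\in k_0(U)$. Applying $v$ shows that $\sum c_j^ph_j$ vanishes on a dense set, and hence identically. Differentiating this equation and using \eqref{xi}, we obtain
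\[\sum c_j^p\eta_j=\xi\Big(\sum c_j\eta_j\Big)-d\Big(\sum c_j^ph_j\Big)=0 .\]
The space of relations is thus stable under raising the coordinates to the $p$-th power. Its reduced echelon basis therefore has entries in $\mathbb F_p$. Since this space has dimension at least $l-d$, at least $l-d$ independent $\mathbb F_p$-combinations of the $\omega_j$ restrict to zero on $U$.

If $d\log\mathbf q$ restricts to zero on $U$, then so does the truncation of $\log\mathbf q$ to order $s<p$. Take $L$ to be spanned by the $a_i$. Then $V_s$ is a subspace of the tangent space of $\A$ annihilated by these $l-d$ forms, and $V_s^0$ is tangent to the fibre of $\pi$. In case (1), Lemma \ref{jets} gives
\[\dim\ws X\le\dim V_s\le r-(l-d)=d+e.\]
In case (2), it gives $\dim B_X\le\dim V_s^0\le d$. In view of \eqref{dim}, both conclusions contradict the hypotheses. The final assertion of the theorem follows from the last part of Lemma \ref{jets}.
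\end{proof}

\begin{thebibliography}{BBM}
\bibitem[AB]{AB} F. Andreatta and A. Bertapelle, \emph{Universal extension crystals of $1$-motives and applications}, J. Pure Appl. Algebra 215 (2011).
\bibitem[BM]{BM} A. Bertapelle and N. Mazzari, \emph{On deformations of $1$-motives}, Canad. Math. Bull. 62 (2019).
\bibitem[BBM]{BBM} P. Berthelot, L. Breen and W. Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, 1982.
\bibitem[Bl]{Bl} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in Motives, Proc. Sympos. Pure Math. 55, Part 2, 1994.
\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem[Bu]{Bu} A. Buium, \emph{Geometry of $p$-jets}, Duke Math. J. 82 (1996).
\bibitem[De1]{DI} P. Deligne, \emph{Cristaux ordinaires et coordonn\'ees canoniques}, in Lecture Notes in Math. 868, 1981.
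\bibitem[De2]{De} P. Deligne, \emph{Hodge cycles on abelian varieties}, in Lecture Notes in Math. 900, 1982.
\bibitem[Do]{Do} N. Dogra, \emph{$p$-adic approaches to unlikely intersections}, arXiv:2504.10611.
\bibitem[DP]{DP} N. Dogra and S. Pandit, \emph{A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.
\bibitem[DS]{DS} N. Dogra and A. Saha, \emph{Arithmetic jet spaces and the unramified Zilber--Pink conjecture for subvarieties of abelian varieties}, arXiv:2610.17325.
\bibitem[DwO]{DO} B. Dwork and A. Ogus, \emph{Canonical liftings of Jacobians}, Compositio Math. 58 (1986).
\bibitem[Ga1]{G1} Z. Gao, \emph{Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compos. Math. 156 (2020).
\bibitem[Ga2]{G2} Z. Gao, \emph{Generic rank of Betti map and unlikely intersections}, Compos. Math. 156 (2020); corrigendum, 157 (2021).
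\bibitem[GH]{GH} Z. Gao and P. Habegger, \emph{The relative Manin--Mumford conjecture}, arXiv:2303.05045.
\bibitem[Gr]{Gr} M. Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES 31 (1966).
\bibitem[Ha]{Ha} P. Habegger, \emph{The Tate--Voloch conjecture in a power of a modular curve}, Int. Math. Res. Not. (2014).
\bibitem[Ka]{Ka} N. Katz, \emph{Serre--Tate local moduli}, in Lecture Notes in Math. 868, 1981.
\bibitem[LV]{LV} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).
\bibitem[Mo]{Mo} B. Moonen, \emph{Linearity properties of Shimura varieties}, I, J. Algebraic Geom. 7 (1998); II, Compositio Math. 114 (1998).
\bibitem[No]{No} R. Noot, \emph{Models of Shimura varieties in mixed characteristic}, J. Algebraic Geom. 5 (1996).
\bibitem[OA1]{OA1} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026.
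\bibitem[OA2]{OA2} \emph{Effective Zilber--Pink for mixed Shimura varieties}, OpenAI Math Release preprint, December 2026.
\bibitem[Qi]{Qi} C. Qiu, \emph{The Manin--Mumford conjecture and the Tate--Voloch conjecture for a product of Siegel spaces}, Algebra Number Theory 17 (2023).
\bibitem[Ra]{Ra} M. Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. 71 (1983).
\bibitem[Ri]{Ri} R. Richard, \emph{Pink and mixed Hybrid Conjecture for $\mathcal A_g$}, arXiv:2612.15064.
\bibitem[Ro]{Ro} D. R\"ossler, \emph{On the Manin--Mumford and Mordell--Lang conjectures in positive characteristic}, Algebra Number Theory 7 (2013).
\bibitem[Scn]{Sca} T. Scanlon, \emph{The conjecture of Tate and Voloch on $p$-adic proximity to torsion}, Int. Math. Res. Not. (1999).
\bibitem[Scr]{Sc} D. Scarponi, \emph{Sparsity of $p$-divisible unramified liftings for subvarieties of abelian varieties with trivial stabilizer}, arXiv preprint, 2016.
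\bibitem[Si]{Si} A. Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).
\bibitem[TV]{TV} J. Tate and J. F. Voloch, \emph{Linear forms in $p$-adic roots of unity}, Int. Math. Res. Not. (1996).
\bibitem[Za]{Za} Yu. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. 79 (1985).
\end{thebibliography}
\end{document}
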